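\documentclass[prd,amsmath,amssymb]{revtex4}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\R}{{\mathcal R}}
\newcommand{\W}{{\mathcal W}}
\newcommand{\xb}{{\boldsymbol x}}
\newcommand{\ev}[2]{\langle #1\rangle_{#2}}

\begin{document}

\title{Quantum Energy Inequalities for general quantum field theories: Almost linear energy bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a quantum energy inequality in Minkowski space of dimension $d\ge4$ which places no restriction on the interaction. Suppose that a theory has the Bisognano--Wichmann property, and that its stress-energy tensor is local, has canonical dimension, and is bounded by some power of the Hamiltonian $H$. Then every spacetime average of the stress-energy tensor is bounded by a multiple of $(1+H)\log^8(2+H)$. The negative energy in a region therefore exceeds the total energy by at most a logarithmic factor. The power of $H$ is optimal, even for the lower bound alone. More generally, for $d\ge3$, a field of dimension $\Delta$ and spin $J\le2$ with $0<\Delta-J\le d-2$ is bounded by $(1+H)^{(\Delta-J)/(d-2)}$, up to logarithms. The main tool is an inequality by which the energy controls how the expectation value of any bounded positive local observable varies under translations and boosts.
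\end{abstract}

\maketitle

\section{Introduction}

Since the work of Ford~\cite{Ford}, quantum energy inequalities (QEIs) have been the main tool for deciding how negative the energy density of a quantum field can be. For free fields they are known in arbitrary globally hyperbolic spacetimes~\cite{Few00,FS}. Fewster and Pfenning~\cite{FP} showed how local covariance turns them into {\em a priori} constraints on Casimir energy densities. These results rest on writing the energy density as a sum of squares of free fields. Real matter interacts, however, and little is known about the negative energy that an interacting field can carry in four dimensions. This paper gives a bound which uses no field equation and no Lagrangian.

One example limits what a general answer can say. Fewster and Osterbrink~\cite{FO} showed that the nonminimally coupled scalar field has no state-independent QEI. As we recall in Sec.~\ref{sec:free}, its averaged energy density can be as negative as a fixed multiple of the total energy. So the best growth one can hope for, in a lower bound valid in all theories, is linear in the Hamiltonian $H$. We will obtain this growth up to a logarithm.

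The setting is a local net of observables with a unique vacuum and the Bisognano--Wichmann property. We assume that the fields of interest are affiliated with the net and are bounded by {\em some} power of $H$, with the short-distance scaling appropriate to their dimension. Precise statements are in Sec.~\ref{sec:prelim}. Three consequences in four dimensions will illustrate the results. In each, $f$ is a real test function, $f_\tau(x)=\tau^{-4}f(x/\tau)$ with $0<\tau\le1$ in a fixed unit of length, and $C$ is independent of $\tau$ and of the state $\psi$.

{\noindent\em Example 1:} The stress-energy tensor obeys
\begin{equation}
\ev{T_{\mu\nu}(f_\tau)}{\psi}\ge-\frac{C}{\tau^4}\,\ev{(1+\tau H)\log^8(2+\tau H)}{\psi},
\label{eq:intro}
\end{equation}
together with the corresponding upper bound.

{\noindent\em Example 2:} Suppose that a state with spectral support in $H\le E$ has averaged energy density $\ev{T_{00}(f_\tau)}{\psi}=-\rho$. Then
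\begin{equation}
\rho\tau^3\le C(E+\tau^{-1})\log^8(2+\tau E).
\end{equation}
If $\psi$ describes an entire Casimir apparatus, plates included, this bounds the negative energy in any region in terms of the mass of the apparatus, whatever its material.

{\noindent\em Example 3:} A scalar field $\Phi$ of dimension $\Delta\le2$ obeys
\begin{equation}
|\ev{\Phi(f_\tau)}{\psi}|\le C\tau^{-\Delta}\ev{(1+\tau H)^{\Delta/2}\log^7(2+\tau H)}{\psi}.
\end{equation}
A current of dimension three obeys the same bound, with prefactor $\tau^{-3}$ and with the first power of $1+\tau H$.

Some remarks on earlier work will put these statements in context. In two dimensions, state-independent QEIs hold for conformal field theories~\cite{FH} and for the massive Ising model~\cite{BCF}. The stress tensor of a two-dimensional conformal theory also obeys a linear energy bound, which follows from the Virasoro algebra~\cite{BSM}. In higher dimensions the general results are more limited; see~\cite{Fliss} for a recent review. Bostelmann and Fewster~\cite{BF} derived inequalities from operator product expansions, but without a direct link to the energy density. Much, Passegger and Verch~\cite{MPV} assumed, as we do, an affiliated energy density with a polynomial energy bound, and obtained an approximate inequality formulated in terms of modular theory. There are also physical arguments for large $N$ conformal theories~\cite{FFKP}, and for averages which extend uniformly over all transverse directions~\cite{FR}.

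Polynomial energy bounds themselves are a standard requirement on pointlike fields~\cite{FrH}. Dimensional analysis suggests the power $H^d$ for the stress-energy tensor at a point. To our knowledge, no model-independent argument has identified the correct power for its spacetime averages when $d>2$. Our theorem says that any power may be replaced by the first, at the cost of logarithms. The bound is two-sided, and so it is an energy bound as well as a QEI. We do not claim that negative energies are of lower order than positive ones.

The proof has two parts. The first shows that the square root of the expectation value of a positive local observable has its gradient controlled by the energy. This resembles the Hoffmann-Ostenhof inequality for many-body densities~\cite{HO} and, more distantly, Buchholz's harmonic analysis of local operators~\cite{Buch}. It is proved using passivity~\cite{PW}, whose relation to QEIs was explained in~\cite{FV}. To treat boosts we use Wall's `ant formula'~\cite{Wall,CF,HL,Faulkner}, in the same way as in the recent proof of a quantum dominant energy condition~\cite{HLM}. The second part expands a smeared field as a telescoping sum of {\em bounded} operators, localised in thin boosted boxes. These boxes were suggested by the pencils of null quantisation~\cite{Wall12} and by the light-cone arguments of~\cite{CTT}.

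Section~\ref{sec:local} states the assumptions and proves the gradient bounds. Section~\ref{sec:general} derives the energy bounds, which are Theorems~\ref{thm:fields} and~\ref{thm:T}. Specific settings, and the optimality of the exponent, are discussed in Sec.~\ref{sec:specific}. A summary follows, and two technical lemmas are proved in the appendices.

\section{Energy and local observables}\label{sec:local}

\subsection{Preliminaries}\label{sec:prelim}

We work in Minkowski space of dimension $d\ge3$, with $\|x\|=|x^0|+|\xb|$ and double cones $O_r=\{\|x\|<r\}$. Put $u=x^0+x^1$, $v=x^0-x^1$ and $y=(x^2,\ldots,x^{d-1})$. The boost $\Lambda_\eta(u,v,y)=(e^\eta u,e^{-\eta}v,y)$ obeys $\|\Lambda_\eta x\|\le e^{|\eta|}\|x\|$. Our assumptions on the theory are the following~\cite{Haag}.
\begin{enumerate}
\item[(A1)] $O\mapsto\A(O)$ is an isotonous net of von Neumann algebras which commute at spacelike separation. It is covariant under a strongly continuous unitary representation $U$ of the proper orthochronous Poincar\'e group, obeying the spectrum condition. We write $U(te_0)=e^{itH}$ and $U(\Lambda_\eta)=e^{i\eta K}$, and $P^i$ for the momenta.
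\item[(A2)] There is a Poincar\'e invariant unit vector $\Omega$, which is cyclic for the union of the local algebras and spans the translation invariant vectors. Its state is denoted by $\omega$.
\item[(A3)] Let $\A(W)$ be generated by the local algebras in the wedge $W=\{x^1>|x^0|\}$. Then $\Omega$ is cyclic and separating for $\A(W)$, with modular operator $e^{-2\pi K}$.
\end{enumerate}
Assumption (A3) is the Bisognano--Wichmann property, which holds for nets generated by Wightman fields with finitely many components~\cite{BW}.

Let $\alpha_{x,\eta}$ be conjugation by $U(x)U(\Lambda_\eta)$, so that $\alpha_{x,\eta}\alpha_{x',\eta'}=\alpha_{x+\Lambda_\eta x',\eta+\eta'}$. The measure $d^dx\,d\eta$ is invariant on this group. An operator $A$ is {\em smooth} if $\alpha_{x,\eta}(A)$ is smooth in norm. If $V$ is a smooth unitary and $G$ is a generator of the group, then $V^*GV-G$ means the bounded operator $V^*[G,V]$.

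We write $\ev{A}{\psi}=\langle\psi,A\psi\rangle$ and $\D=\bigcap_nD(H^n)$. The spectral projection of $H$ for $[0,E]$ is $\Pi_E$, and vectors in its range are said to have {\em energy at most $E$}. The boost $U(\Lambda_\eta)$ increases both the maximal and the mean energy by a factor of at most $e^{|\eta|}$. For a test function $f$ we set
\begin{equation}
f_r(x)=r^{-d}f(x/r),\qquad \|f\|_N=\sum_{|\beta|\le N}\|\partial^\beta f\|_{L^1}.
\end{equation}

\begin{Def}\label{def:field}
A {\em field of dimension $\Delta$} is a hermitian, translation covariant, operator-valued distribution $\Phi$ on $\D$, with $\Phi(f)\D\subset\D$, such that:

(F1) for real $f$ supported in a double cone $O$, the closure of $\Phi(f)$ is affiliated with $\A(O)$;

(F2) there are integers $q,m\ge1$ and a constant $C_0$ with
\begin{equation}
\|\Phi(f_r)\psi\|\le C_0\,r^{-\Delta}\|f\|_{C^m}\|(1+rH)^q\psi\|
\label{eq:F2}
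\end{equation}
for all $f\in C_0^\infty(O_1)$, $\psi\in\D$ and $0<r\le1$.

The field has {\em weight $J$} if $\alpha_{0,\eta}(\Phi(x))=e^{J\eta}\Phi(\Lambda_\eta x)$.
\end{Def}

For example, a tensor field of rank $J$, contracted $J$ times with the null vector $e_0+e_1$, has weight $J$. By a partition of unity, Eq.~\eqref{eq:F2} holds on any fixed compact set in place of $O_1$, with another constant. We do not assume that $\Phi(f)$ is essentially self-adjoint.

Below, $C$ denotes constants depending only on $d,\Delta,J,q,m,C_0$ and on fixed auxiliary functions and sets. This uniformity is useful. For $0<\tau\le1$, the {\em rescaled theory} with algebras $\A(\tau O)$, Hamiltonian $\tau H$ and field $f\mapsto\tau^\Delta\Phi(f_\tau)$ obeys all our assumptions with the same constants. An estimate at unit scale therefore gives estimates at all smaller scales.

\subsection{Passivity for boosts}

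Since $H\ge0$, unitary operations cannot extract more energy from a state than it contains. We need a version of this fact for the boost generator, which is not bounded below. Let $W_a=W+ae_1$. The boosts preserving $W_a$ are generated by $K_a=K-aH$.

For a translate $\W$ of $W$ and a unit vector $\varphi$, let $S(\varphi;\W)$ be Araki's relative entropy of the state $\varphi$ with respect to $\omega$ on $\A(\W)$. Translations along $n_\pm=\pm e_0+e_1$ map $\W$ into itself, and are implemented by $e^{\pm isP_\pm}$, with $P_\pm=H\mp P^1\ge0$. Define
\begin{equation}
\E_\pm(\varphi;\W)=\inf\big\{\|P_\pm^{1/2}\varphi'\|^2:\ \varphi'\hbox{ and }\varphi\hbox{ induce the same state on }\A(\W)\big\}.
\end{equation}
These quantities are evidently increasing in $\W$. The ant formula states that, if $S(\varphi;\W)<\infty$ and $s>0$, then
\begin{equation}
S(\varphi;\W)-S(\varphi;\W+sn_\pm)=2\pi\int_0^s\E_\pm(\varphi;\W+s'n_\pm)\,ds'.
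\label{eq:ant}
\end{equation}
It was conjectured in~\cite{Wall} and proved in~\cite{CF}; see also~\cite{HL}. The form~\eqref{eq:ant} is Theorem~1 of~\cite{Faulkner}. That theorem applies to any von Neumann algebra with a cyclic and separating vector, and any half-sided translation which fixes the vector and has positive generator. The lower sign reduces to the upper one by complex conjugation.

Write $\E=(\E_++\E_-)/2$, so that $0\le\E(\varphi;\W)\le\ev{H}{\varphi}$. For $L>0$ we have $Le_1=\frac L2(n_++n_-)$. Two applications of Eq.~\eqref{eq:ant}, and monotonicity, give (cf.~\cite{HLM})
\begin{equation}
2\pi L\,\E(\varphi;W_{a+L})\le S(\varphi;W_a)-S(\varphi;W_{a+L})\le2\pi L\,\E(\varphi;W_a).
\label{eq:sandwich}
\end{equation}

Now let $\psi=A\Omega$ be a unit vector, with $A$ smooth and local. Let $V$ be a smooth local unitary in $\A(W_a)$ which commutes with $\A(W_{a+L})$. By Lemma~\ref{lem:entropy}, the entropies of $\psi$ are finite, and
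\begin{equation}
S(V\psi;W_a)=S(\psi;W_a)+2\pi\ev{V^*K_aV-K_a}{\psi}.
\end{equation}
On $\A(W_{a+L})$ the vectors $V\psi$ and $\psi$ induce the same state. We apply the lower bound in Eq.~\eqref{eq:sandwich} to $V\psi$ and the upper bound to $\psi$, and find
\begin{equation}
\ev{V^*K_aV-K_a}{\psi}\ge-L\big[\E(\psi;W_a)-\E(\psi;W_{a+L})\big].
\end{equation}
Summed over disjoint slabs, the right-hand side is at least $-L\ev{H}{\psi}$. The vectors $A\Omega$ form a dense subspace of $D(H)$ which is invariant under $e^{itH}$, and hence a core for $H$. The left-hand side is the expectation value of a bounded operator, so we have the following result.

\begin{Prop}\label{prop:passive}
Let $a_j=a_0+jL$. For finitely many $j$, let $V_j$ be a smooth local unitary in $\A(W_{a_j})\cap\A(W_{a_{j+1}})'$. Then, for every $\psi\in D(H)$,
\begin{equation}
\sum_j\ev{V_j^*K_{a_j}V_j-K_{a_j}}{\psi}\ge-L\ev{H}{\psi}.
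\end{equation}
\end{Prop}

\subsection{Gradient bounds for positive observables}

Fix a probability density $\chi(x,\eta)=\chi_0(x)\kappa(\eta)$, supported in $O_1\times[-1,1]$, of the form $\chi=\zeta^2$ with $\zeta$ smooth. Given $B\in\A(O_r)$ with $0\le B\le1$, and a unit vector $\psi\in\D$, define
\begin{equation}
\widetilde B=\int r^{-d}\chi(z/r,\sigma)\,\alpha_{z,\sigma}(B)\,d^dz\,d\sigma,\qquad
b(x,\eta)=\ev{\alpha_{x,\eta}(\widetilde B)}{\psi}.
\label{eq:b}
\end{equation}
Then $\widetilde B$ is smooth, belongs to $\A(O_{4r})$, and obeys $0\le\widetilde B\le1$. One may think of $b$ as the probability that a detector responds when it is placed at $x$ with rapidity $\eta$. We will bound the derivatives of $\sqrt b$. By a change of units and a time translation of $\psi$, it is enough to do so for $r=1$ and $x^0=0$.

Let $G$ be one of the generators $H$, $H-P^i$ or $K+5H$, and put $A=i[G,\widetilde B]$. Then $A=\int(D\chi)\,\alpha_{z,\sigma}(B)\,d^dz\,d\sigma$ for a smooth vector field $D$ on the group. Since $D\chi=2\zeta D\zeta$ and $B^2\le B$, the Cauchy--Schwarz inequality gives
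\begin{equation}
\|A\varphi\|\le2\|D\zeta\|_{L^2}\Big(\int\chi\,\|\alpha_{z,\sigma}(B)\varphi\|^2\Big)^{1/2}\le C\ev{\widetilde B}{\varphi}^{1/2}
\label{eq:closure}
\end{equation}
for every vector $\varphi$. In particular, $\sqrt b$ is locally Lipschitz. We also have $\|\widetilde B\varphi\|\le\ev{\widetilde B}{\varphi}^{1/2}$, and so $|\ev{[A,\widetilde B]}{\varphi}|\le2C\ev{\widetilde B}{\varphi}$. The expectation value of $\widetilde B$ is constant along the curve $s\mapsto e^{is\widetilde B}\varphi$. Taylor's formula therefore gives, for all real $s$,
\begin{equation}
\ev{e^{-is\widetilde B}Ge^{is\widetilde B}-G}{\varphi}\le s\ev{A}{\varphi}+Cs^2\ev{\widetilde B}{\varphi}.
\label{eq:taylor}
\end{equation}

Let $x$ run over a finite subset of a lattice $\xb_0+10{\mathbb Z}^{d-1}$ in the plane $x^0=0$. Denote the translates of $\widetilde B,A,G$ by $\widetilde B_x,A_x,G_x$, and put $V_x=\exp(is_x\widetilde B_x)$ with arbitrary real $s_x$. We claim that
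\begin{equation}
\sum_x\ev{V_x^*G_xV_x-G_x}{\psi}\ge-10\ev{H}{\psi}.
\label{eq:sum}
\end{equation}
The $V_x$ are localised in mutually spacelike double cones, with room to spare. Hence, for any product $V$ of them and any generator $G'$, the operator $V^*G'V-G'$ is the sum of the corresponding operators for the factors. If $G=H$ or $H-P^i$, then $G_x=G$ and $0\le G\le2H$. The claim follows from $\ev{G}{V\psi}\ge0$, with $V$ the full product. If $G=K+5H$, then $G_x=K_{x^1-5}$. We multiply together the $V_x$ with a common value of $x^1$, and apply Prop.~\ref{prop:passive} with $L=10$.

Insert Eq.~\eqref{eq:taylor} in Eq.~\eqref{eq:sum} and minimise over each $s_x$. This gives
\begin{equation}
\sum_x\frac{\ev{A_x}{\psi}^2}{b(x,0)}\le C\ev{H}{\psi},
\end{equation}
where terms with $b(x,0)=0$ are read as zero. We let the finite set exhaust the lattice, and integrate over $\xb_0\in[0,10]^{d-1}$. For our choices of $G$, the quantities $\ev{A_x}{\psi}$ are $\partial_0b$, $(\partial_0+\partial_i)b$ and $(\partial_\eta+5\partial_0)b$ at $\eta=0$. Taking differences and restoring $r$, we arrive at the following bounds.

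\begin{Prop}\label{prop:gradient}
On every plane of constant $x^0$, and at $\eta=0$,
\begin{equation}
\int\big|\nabla_\xb\sqrt b\,\big|^2\,d^{d-1}\xb\le Cr^{d-2}\ev{H}{\psi},\qquad
\int\big|\partial_\eta\sqrt b\,\big|^2\,d^{d-1}\xb\le Cr^{d}\ev{H}{\psi}.
\label{eq:gradient}
\end{equation}
The constant depends only on $d$ and $\chi$.
\end{Prop}

\subsection{Comparison of positions and frames}

The first bound in Eq.~\eqref{eq:gradient} lets us compare a detector with one far away. By the cluster property~\cite{Haag}, $\alpha_{x,0}(\widetilde B)$ tends weakly to $\omega(B)1$ at spatial infinity. So $\sqrt{b(x,0)}-\sqrt{\omega(B)}$ vanishes there. Hardy's inequality in $\RR^{d-1}$ applies to this function, provided that $d\ge4$.

The second bound lets us compare a moving detector with one at rest. For a bounded region $\R$, put
\begin{equation}
I(\eta)=\int_\R b(x,\eta)\,d^dx.
\end{equation}
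The function $b(x,\eta+\eta')$ for the vector $\psi$ equals $b(\Lambda_\eta^{-1}x,\eta')$ for the vector $U(\Lambda_\eta)^*\psi$. For $\eta\ge0$, that vector has mean energy at most $e^\eta\ev{H}{\psi}$, and $\Lambda_\eta^{-1}\R$ lies in a time slab of thickness $Ce^\eta$. Hence
\begin{equation}
\int_\R\big|\partial_\eta\sqrt{b(x,\eta)}\,\big|^2\,d^dx\le Cr^de^{2\eta}\ev{H}{\psi}.
\end{equation}
Integration in $\eta$, using the triangle inequality in $L^2(\R)$, gives $I(\eta)^{1/2}\le I(0)^{1/2}+Ce^\eta(r^d\ev{H}{\psi})^{1/2}$. These conclusions may be collected as follows.

\begin{Cor}\label{cor:count}
(a) If $d\ge4$, then on every plane of constant $x^0$,
\begin{equation}
\int\frac{\big(\sqrt{b(x,0)}-\sqrt{\omega(B)}\big)^2}{|\xb|^2}\,d^{d-1}\xb\le Cr^{d-2}\ev{H}{\psi}.
\label{eq:hardy}
\end{equation}
In particular, $I(0)\le C\big(\omega(B)+r^{d-2}\ev{H}{\psi}\big)$.

(b) If $d\ge3$ and $\eta\ge0$, then $I(\eta)\le2I(0)+Cr^de^{2\eta}\ev{H}{\psi}$.
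\end{Cor}

\section{Energy bounds: General results}\label{sec:general}

Until Sec.~\ref{sec:T}, $\Phi$ is a field of dimension $\Delta$ and weight $J$, with
\begin{equation}
0\le J\le2,\qquad 0<p\le1,\qquad\hbox{where}\quad p=\frac{\Delta-J}{d-2}.
\label{eq:range}
\end{equation}
The case of most interest is a null component of the stress-energy tensor, with $J=2$ and $p=1$. When that field is expanded in boxes of null length $\ell$ and transverse size $r$, each box enters with the large coefficient $\ell^{-2}r^{-(d-2)}$. Corollary~\ref{cor:count} will show that a box is far from the vacuum with probability of order at most $\ell^2r^{d-2}E$. The product is $E$, and only logarithmically many box shapes will be needed.

\subsection{Truncated fields}

Let $h$ be the probability density on $(-1,1)$ proportional to $\exp(-1/(1-s^2))$. It obeys $\|h^{(j)}\|_\infty\le C^{j+1}(j!)^2$. With $h_r(s)=h(s/r)/r$, set
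\begin{equation}
\theta=h_1*h_{1/2}*h_{1/4}*\cdots.
\end{equation}
This is an even probability density supported in $[-2,2]$. It obeys the same derivative bounds as $h$, and $\theta_r=h_r*\theta_{r/2}$. Define probability densities on spacetime by
\begin{equation}
F^{\ell,\ell'}(x)=2\,\theta_\ell(u)\,\theta_{\ell'}(v)\prod_i\theta_r(y^i),\qquad r=\sqrt{\ell\ell'},
\end{equation}
and let $F=F^{1,1}$. If $e^\eta=\ell/r$, then $F^{\ell,\ell'}=F_r\circ\Lambda_\eta^{-1}$. Consequently,
\begin{equation}
\Phi(F^{\ell,\ell'})=e^{-J\eta}r^{-\Delta}\,\alpha_{0,\eta}(X_r),\qquad X_r:=r^\Delta\Phi(F_r).
\label{eq:box}
\end{equation}

Given $\lambda>0$, let $Q$ be the spectral projection of $|\overline{X_r}|$ for $[0,\lambda]$, and put $Y_r=Q\overline{X_r}Q$. This operator is self-adjoint and has norm at most $\lambda$. By (F1) it belongs to $\A(O_{Cr})$. Lemma~\ref{lem:moments} shows that for every integer $M\ge1$ there is a level $\lambda\le CM^{3q}$, independent of $r\le1$, such that
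\begin{equation}
\|(X_r-Y_r)\varphi\|\le\lambda e^{-2M}\|\varphi\|\qquad\hbox{if $\varphi$ has energy at most $3/r$.}
\label{eq:trunc}
\end{equation}

\subsection{A sequence of boxes}\label{sec:boxes}

Let $\psi$ be a unit vector of energy at most $E$, where $E\ge2$. Put
\begin{equation}
n=\lceil\log_2E\rceil,\qquad M=\lceil\Delta n\rceil,\qquad\delta=e^{-2M},
\end{equation}
and choose $\lambda\le C\log^{3q}E$ as in Eq.~\eqref{eq:trunc}. For $0\le k\le2n$, define
\begin{equation}
(\ell_k,\ell_k')=\begin{cases}(1,\,4^{-k}),&k\le n,\\(4^{n-k},\,4^{-n}),&k\ge n,\end{cases}
\qquad r_k=2^{-k},\qquad e^{\eta_k}=\ell_k/r_k.
\end{equation}
The unit box is thus first narrowed to a thin null pencil, and then shortened until it is again at rest. We have $\eta_k\ge0$, $\eta_0=\eta_{2n}=0$ and $|\eta_{k+1}-\eta_k|=\log2$.

Write $F^k$, $X_k$ and $Y_k$ for the objects belonging to the $k$th box. Equation~\eqref{eq:box} reads $\Phi(F^k)=c_k\alpha_{0,\eta_k}(X_k)$, where
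\begin{equation}
c_k=e^{-J\eta_k}r_k^{-\Delta}=\ell_k^{-J}r_k^{-p(d-2)}.
\end{equation}
Note that $c_0=1$, $c_{k+1}/c_k\le2^{\Delta+J}$, and $c_k\delta\le1$.

No side of the box grows as $k$ increases. The relation $\theta_r=h_r*\theta_{r/2}$ therefore gives $F^k=\mu_k*F^{k+1}$, where $\mu_k$ is a probability measure supported in $\{|u|\le2\ell_k,\ |v|\le2\ell'_k,\ |y^i|\le r_k\}$. In the rest frame of the $k$th box, this says that
\begin{equation}
X_k=\frac{c_{k+1}}{c_k}\int\alpha_{\Lambda_{\eta_k}^{-1}a,\;\eta_{k+1}-\eta_k}(X_{k+1})\,d\mu_k(a)
\label{eq:refine}
\end{equation}
on $\D$. The truncated fields fail to obey this identity by the amount
\begin{equation}
Z_k=Y_k-\frac{c_{k+1}}{c_k}\int\alpha_{\Lambda_{\eta_k}^{-1}a,\;\eta_{k+1}-\eta_k}(Y_{k+1})\,d\mu_k(a).
\end{equation}
The operator $Z_k$ is self-adjoint. It belongs to $\A(O_{cr_k})$, with $c$ depending only on $d$, and $\|Z_k\|\le C_1\lambda$, where $C_1=1+2^{\Delta+J}$. Set $B_k=|Z_k|/(C_1\lambda)$, so that $0\le B_k\le1$. Subtracting Eq.~\eqref{eq:refine} and using Eq.~\eqref{eq:trunc} at both scales, we get
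\begin{equation}
\|B_k\varphi\|\le\delta\|\varphi\|\qquad\hbox{if $\varphi$ has energy at most $3/r_k$.}
\label{eq:Bsmall}
\end{equation}
Here the boost by $\log2$ at most doubles the energy, while $r_{k+1}=r_k/2$. In particular, $\omega(B_k)\le\delta$.

Let $\nu_k=\mu_0*\cdots*\mu_{k-1}$, with $\nu_0$ the point mass at the origin. Since $F=\nu_k*F^k$, all these measures are supported in a fixed bounded set. Successive differences of the operators $c_k\int\alpha_{a,\eta_k}(Y_k)\,d\nu_k(a)$ are given by the $Z_k$, and so
\begin{equation}
\Phi(F)=Y_0-\sum_{k=0}^{2n-1}c_k\int\alpha_{a,\eta_k}(Z_k)\,d\nu_k(a)+c_{2n}\int\alpha_{a,0}(X_{2n}-Y_{2n})\,d\nu_{2n}(a).
\label{eq:telescope}
\end{equation}

Apply $\alpha_{x,\sigma}$ to this identity and average with $\chi(x,\sigma)$. The left-hand side becomes $\Phi(g)$, where $g\ge0$ is a nonzero test function which does not depend on $E$. Now take the expectation value in $\psi$. The first term is at most $\lambda$ in modulus. So is the last, by Eq.~\eqref{eq:trunc} and $c_{2n}\delta\le1$. Because $\pm Z_k\le C_1\lambda B_k$ and $\chi_0$ is bounded, the $k$th term of the sum is bounded in modulus by
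\begin{equation}
C\lambda c_k\int_{\R_0}d^dx\int d\sigma\,\kappa(\sigma)\,\ev{\alpha_{x,\eta_k+\sigma}(B_k)}{\psi},
\label{eq:term}
\end{equation}
where $\R_0$ is a fixed bounded region.

Let $b_k$ and $I_k$ be the functions of Sec.~\ref{sec:local} for $B=B_k$, $r=cr_k$ and $\R=\R_0+O_c$. At rapidity $\eta_k$, the smearing in Eq.~\eqref{eq:b} displaces $x$ by $\Lambda_{\eta_k}z$, and $\|\Lambda_{\eta_k}z\|<cr_ke^{\eta_k}=c\ell_k\le c$. The double integral in Eq.~\eqref{eq:term} is therefore at most $I_k(\eta_k)$. We now show that
\begin{equation}
c_kI_k(\eta_k)\le CE^p\qquad(0\le k<2n).
\label{eq:key}
\end{equation}

{\noindent\em The case $k<n$.} Here $\ell_k=1$, so $r_k^de^{2\eta_k}=r_k^{d-2}$. For $d\ge4$, both parts of Cor.~\ref{cor:count}, together with $b_k\le1$, give
\begin{equation}
I_k(\eta_k)\le C\big(\delta+\min\{1,r_k^{d-2}E\}\big)\le C\big(\delta+(r_k^{d-2}E)^p\big).
\end{equation}
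For $d=3$ the same bound follows from $b_k\le1$ alone, since $r_kE>1$. Multiplication by $c_k=r_k^{-p(d-2)}$ gives Eq.~\eqref{eq:key}.

{\noindent\em The case $k\ge n$.} Here $r_kE\le1$. Translates of $\psi$, boosted by a rapidity of at most one, have energy at most $3/r_k$. So Eq.~\eqref{eq:Bsmall} shows that $b_k(x,0)\le\delta$ for all $x$. By Cor.~\ref{cor:count}(b), $I_k(\eta_k)\le C(\delta+r_k^{d-2}\ell_k^2E)$. Hence
\begin{equation}
c_kI_k(\eta_k)\le C\big(1+\ell_k^{2-J}\,r_k^{(1-p)(d-2)}E\big)\le CE^p,
\end{equation}
using $J\le2$, $p\le1$ and $r_k\le1/E$.

The sum in Eq.~\eqref{eq:telescope} has $2n$ terms, so $|\ev{\Phi(g)}{\psi}|\le Cn\lambda E^p$. With the notation
\begin{equation}
w_{p,a}(E)=(1+E)^p\log^a(2+E),\qquad\|A\|_{(E)}=\|\Pi_EA\Pi_E\|,
\end{equation}
and after normalising $g$, the outcome is as follows.

\begin{Prop}\label{prop:single}
There is a probability density $g\in C_0^\infty(\RR^d)$, depending only on $d$ and $J$, such that $\|\Phi(g)\|_{(E)}\le Cw_{p,3q+1}(E)$ for all $E\ge0$.
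\end{Prop}

\subsection{General sampling functions}\label{sec:sampling}

Write $w=w_{p,3q+1}$. Applied to the rescaled theories, Prop.~\ref{prop:single} gives $\|\Phi(g_\tau)\|_{(E)}\le C\tau^{-\Delta}w(E)$ for $\tau\le1$. Given $f\in C_0^\infty(\RR^d)$, define
\begin{equation}
f^{(0)}=f,\qquad f^{(j+1)}=f^{(j)}-g_{2^{-j}}*f^{(j)}.
\end{equation}
The map $f\mapsto f-g_\tau*f$ has norm at most $2$ on $L^1$ and on $L^\infty$. In either norm it gains a factor $C\tau$ at the cost of one derivative. Fix an integer $N>\Delta+1$, and use this gain in the last $N$ steps. Then
\begin{equation}
\|f^{(j)}\|_{L^1}\le C2^{j(1-N)}\|f\|_N.
\end{equation}
In the same way, $f^{(j)}\to0$ uniformly with all derivatives, and the supports stay in a compact set. So $f=\sum_jg_{2^{-j}}*f^{(j)}$ in $C_0^\infty$. As $\|\cdot\|_{(E)}$ is translation invariant,
\begin{equation}
\|\Phi(f)\|_{(E)}\le\sum_j\|f^{(j)}\|_{L^1}\|\Phi(g_{2^{-j}})\|_{(E)}\le Cw(E)\|f\|_N.
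\label{eq:allf}
\end{equation}

It remains to remove the energy cutoff. Let $\Pi^{(i)}$ be the spectral projection of $1+H$ for $[2^i,2^{i+1})$. If $i\ge j+2$, the two spectral intervals are separated by a gap of at least $2^{i-1}$. The identity
\begin{equation}
\Pi^{(i)}A\Pi^{(j)}=\int_0^\infty e^{-tH}\,\Pi^{(i)}[H,A]\Pi^{(j)}\,e^{tH}\,dt
\end{equation}
then bounds the block of $A$ by $2^{1-i}$ times that of $[H,A]$. We use this three times, with $[H,\Phi(f)]=i\Phi(\partial_0f)$ and Eq.~\eqref{eq:allf}, to find
\begin{equation}
\|\Pi^{(i)}\Phi(f)\Pi^{(j)}\|\le C2^{-3i}w(2^{i+1})\|f\|_{N+3}\le C2^{-i}\|f\|_{N+3}.
\end{equation}
These blocks and their adjoints therefore sum to a bounded operator. The remaining blocks have $|i-j|\le1$ and norm at most $Cw(2^i)\|f\|_N$. It follows that $\Phi(f)w(H)^{-1}$ and $w(H)^{-1/2}\Phi(f)w(H)^{-1/2}$ both have norm at most $C\|f\|_{N+3}$.

The first of these bounds, applied to every rescaled theory, shows that (F2) holds with $q=2$ and $m=N+3$. We may therefore repeat the whole argument with $3q+1=7$. Rescaling once more, and renaming $N$, we obtain our first main result.

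\begin{Thm}\label{thm:fields}
Assume (A1)--(A3) in dimension $d\ge3$. Let $\Phi$ be a field of dimension $\Delta$ and weight $J\in[0,2]$, and suppose that $p=(\Delta-J)/(d-2)$ lies in $(0,1]$. Then there are $C$ and $N$ such that
\begin{align}
|\ev{\Phi(f_\tau)}{\psi}|&\le C\tau^{-\Delta}\|f\|_N\,\ev{w_{p,7}(\tau H)}{\psi},\label{eq:form}\\
\|\Phi(f_\tau)\psi\|&\le C\tau^{-\Delta}\|f\|_N\,\|w_{p,7}(\tau H)\psi\|\label{eq:op}
\end{align}
for all $f\in C_0^\infty(\RR^d)$, $\psi\in\D$ and $0<\tau\le1$.
\end{Thm}

Rotations commute with $H$, so the direction of the boost plays no role. In particular, the theorem covers the contraction of a current of dimension $d-1$ with any null vector, and hence all of its components. This establishes Example~3.

\subsection{The stress-energy tensor}\label{sec:T}

Let $T_{\mu\nu}$ be a symmetric, conserved, Poincar\'e covariant tensor field whose components have dimension $d$ in the sense of Def.~\ref{def:field}. Let $\Theta$ be its trace and $T^\circ_{\mu\nu}$ its traceless part. For a null vector $k$, the field $T_{\mu\nu}k^\mu k^\nu$ has $J=2$ and $p=1$, after a rotation. Finitely many such contractions span the components of $T^\circ$. Thus Theorem~\ref{thm:fields} applies to $T^\circ$.

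To bound the energy density we also need the trace, for which we take $d\ge4$. The idea is to use conservation to spread the sampling function over a very large region, where Hardy's inequality applies.

Let $E\ge2$ and $X=\Theta(F)$. Let $Y\in\A(O_c)$ be the truncation of $X$ at the level $\lambda=E^{2q}$. By Eq.~\eqref{eq:tail} below and (F2),
\begin{equation}
\|(X-Y)\varphi\|\le2\lambda^{-1}\|X^2\varphi\|\le C\|\varphi\|
\label{eq:tracetrunc}
\end{equation}
for vectors of energy at most $3E$. In particular $|\omega(Y)|\le C$. Smearing $X$ as in Eq.~\eqref{eq:b}, with $r=c$, gives $\Theta(g')$ for a fixed probability density $g'\in C_0^\infty(\RR^d)$.

Conservation means that $\Theta(\partial_\nu f)=-d\,T^\circ_{\mu\nu}(\partial^\mu f)$. Since $R\,\partial_RF_R=-\partial_\nu(x^\nu F_R)$, we have
\begin{equation}
R\,\frac{\partial}{\partial R}\,\Theta(g'*F_R)=d\,T^\circ_{\mu\nu}\big(g'*(\partial^\mu(x^\nu F))_R\big).
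\end{equation}
The test functions on the right have $\|\cdot\|_N$ bounded independently of $R$. Therefore, for $R\ge1$,
\begin{equation}
\|\Theta(g'*F)-\Theta(g'*F_R)\|_{(E)}\le Cw_{1,7}(E)\log R.
\label{eq:spread}
\end{equation}

Next let $\psi$ be a unit vector of energy at most $E$, and form the function $b$ for $B=(\lambda+Y)/(2\lambda)$. We have $|b-\omega(B)|\le2|\sqrt b-\sqrt{\omega(B)}|$. The density $F_R$ is bounded by $CR^{-d}$ and is supported in $O_{CR}$. Equation~\eqref{eq:tracetrunc}, the Cauchy--Schwarz inequality and Eq.~\eqref{eq:hardy} now give
\begin{equation}
|\ev{\Theta(g'*F_R)}{\psi}|\le C+2\lambda\int F_R(x)\,|b(x,0)-\omega(B)|\,d^dx\le C+C\lambda\,(R^{3-d}E)^{1/2}.
\end{equation}
For $R=\lambda^2E$ this is bounded by a constant, while $\log R\le C\log E$. By Eq.~\eqref{eq:spread}, $\|\Theta(g'*F)\|_{(E)}\le Cw_{1,8}(E)$, and the same holds in every rescaled theory. The passage to general $f$ and the removal of the cutoff in Sec.~\ref{sec:sampling} now apply, with $g'*F$ in place of $g$. This gives the second main result, which contains Examples~1 and~2.

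\begin{Thm}\label{thm:T}
Assume (A1)--(A3) in dimension $d\ge4$. Let $T_{\mu\nu}$ be a symmetric, conserved, covariant tensor field of dimension $d$. Then there are $C$ and $N$ such that
\begin{equation}
|\ev{T_{\mu\nu}(f_\tau)}{\psi}|\le\frac{C\|f\|_N}{\tau^d}\,\ev{(1+\tau H)\log^8(2+\tau H)}{\psi}
\label{eq:main}
\end{equation}
for all $f\in C_0^\infty(\RR^d)$, $\psi\in\D$ and $0<\tau\le1$. The corresponding bound on $\|T_{\mu\nu}(f_\tau)\psi\|$ also holds. For the traceless part, and hence for the null energy, the power $8$ may be replaced by $7$, and $d=3$ is allowed.
\end{Thm}

\section{Calculations in specific settings}\label{sec:specific}

\subsection{The nonminimally coupled scalar field}\label{sec:free}

The free massless scalar field in $d\ge4$ obeys our assumptions, as do its Wick square and its stress-energy tensor for any curvature coupling $\xi$. We use it to test the exponent, following the observation of~\cite{FO} that negative energies can be scaled up without limit. The classical energy density is
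\begin{equation}
T_{00}=\tfrac12\big(\dot\phi^2+|\nabla\phi|^2\big)-\xi\nabla^2(\phi^2).
\end{equation}
Let $\xi\ne0$, and let $f\ge0$ be any nonzero test function. By cutting off Cauchy data outside a large ball, we obtain a solution with compactly supported data which equals
\begin{equation}
\phi=1+\epsilon\big((x^0)^2+(x^1)^2\big)
\end{equation}
near the support of $f$. There $T_{00}=-4\xi\epsilon+O(\epsilon^2)$, which is negative for small $\epsilon$ of the same sign as $\xi$. In the coherent state $\psi_s$ corresponding to $s\phi$, we therefore have
\begin{equation}
\ev{T_{00}(f)}{\psi_s}=-As^2,\qquad\ev{H}{\psi_s}=A's^2,
\end{equation}
with $A,A'>0$. For $p<1$, Jensen's inequality gives $\ev{(1+H)^p}{\psi_s}=O(s^{2p})$. So no power of $H$ below the first can be used in Eq.~\eqref{eq:intro}, for any such $f$. Coherent states also show that the exponents $p=1/2$ for $\phi$ and $p=1$ for its Wick square, given by Theorem~\ref{thm:fields}, are optimal.

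\subsection{Conformal field theories}

In a dilation covariant theory, Eq.~\eqref{eq:F2} for $r=1$ implies it for every $r>0$, with $\Delta$ the scaling dimension. Assumption (F2) is then just the usual polynomial energy bound. The stress-energy tensor of a conformal theory is traceless. Hence, in any conformal theory in $d\ge3$ which obeys (A1)--(A3) and has an affiliated, polynomially bounded stress-energy tensor, Eq.~\eqref{eq:main} holds at all scales $\tau>0$, with $\log^7$. No assumption is needed on the coupling strength, the central charges or the spectrum of operators.

\subsection{Locally Minkowskian regions}

The method of~\cite{FP} carries our bound to other spacetimes. Suppose that the theory and its stress-energy tensor are locally covariant~\cite{BFV}. Let $\iota$ be a causal isometric embedding of a Minkowski double cone $O$ in a globally hyperbolic spacetime, on which a state $\omega'$ is given. Consider the mixtures of vectors in $\D$ which agree with $\iota^*\omega'$ on the observables of $O$, including $T_{\mu\nu}$. Let ${\sf E}_\tau(\iota^*\omega')$ be the infimum of the expectation value of $w_{1,8}(\tau H)$ over these mixtures, or $+\infty$ if there are none. Applying Theorem~\ref{thm:T} to each of them gives
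\begin{equation}
\ev{T_{\mu\nu}(\iota_*f_\tau)}{\omega'}\ge-C\tau^{-d}\|f\|_N\,{\sf E}_\tau(\iota^*\omega')
\end{equation}
whenever $f_\tau$ is supported in $O$, with components taken in the inertial coordinates supplied by $\iota$. The right-hand side depends only on the state in $\iota(O)$. It measures the least energy with which that local state can be prepared in Minkowski space.

\section{Summary}

We have shown that spacetime averages of the stress-energy tensor are bounded by the first power of the energy, up to logarithms, in a general class of quantum field theories in four or more dimensions. The interaction enters only through the constants in an assumed polynomial bound. The power is optimal, and the argument also gives bounds for currents and for scalar fields of low dimension. The gradient estimates of Prop.~\ref{prop:gradient} involve no fields at all, and may be useful elsewhere.

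The result has limits. No interacting four-dimensional model has been constructed, so the assumptions cannot yet be checked in one. We have not removed the logarithms, which come from the number of box shapes and from the level of truncation, and we do not know whether they are necessary. Finally, the bound depends on the state. Section~\ref{sec:free} shows that this is unavoidable in the class of theories considered, and a state-independent bound would require a further hypothesis.

\appendix

\section{Relative entropy of locally excited states}

\begin{Lem}\label{lem:entropy}
(a) If $V\in\A(W_a)$ is a smooth unitary and $\varphi$ is a unit vector, then
\begin{equation}
S(V\varphi;W_a)=S(\varphi;W_a)+2\pi\ev{V^*K_aV-K_a}{\varphi}.
\end{equation}
(b) If $A$ is smooth and local, and $\|A\Omega\|=1$, then $S(A\Omega;\W)<\infty$ for every translate $\W$ of $W$.
\end{Lem}

{\em Proof:} (a) By (A3), the modular group of $\omega$ on $\A(W_a)$ is $\sigma_t={\rm Ad}\,e^{-2\pi itK_a}$. The Connes cocycle of $\omega(V\cdot V^*)$ relative to $\omega$ is $V^*\sigma_t(V)$. It is differentiable in norm, with derivative $ik$ at $t=0$, where $k=-2\pi(V^*K_aV-K_a)\in\A(W_a)$. So $\omega(V\cdot V^*)$ is the perturbed state $\omega^k$. By unitary invariance, $S(V\varphi;W_a)$ is the entropy of $\varphi$ relative to $\omega^k$. Araki's identity $S(\varrho\|\omega^k)=S(\varrho\|\omega)-\varrho(k)$, valid for normal states $\varrho$~\cite{Araki,OP}, gives the result.

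(b) By monotonicity we may take $\W=W_a$, with $A\in\A(W_a)$. A smooth self-adjoint $A_0$ with $\|A_0\|<1$ is the mean of the smooth unitaries $A_0\pm i(1-A_0^2)^{1/2}$. Thus $A$ is a linear combination of four smooth unitaries $V_i\in\A(W_a)$. Let $\varrho$ be the equal mixture of the states $V_i\Omega$. By (a) and convexity, $S(\varrho\|\omega)<\infty$. The state $\varrho_1$ induced by $A\Omega$ is dominated by a multiple of $\varrho$, so $\varrho=s\varrho_1+(1-s)\varrho_2$ for some $s\in(0,1)$ and some state $\varrho_2$. The standard inequality~\cite{OP}
\begin{equation}
sS(\varrho_1\|\omega)+(1-s)S(\varrho_2\|\omega)\le S(\varrho\|\omega)+\log2
\end{equation}
shows that $S(\varrho_1\|\omega)$ is finite. $\Box$

\section{A lemma on truncation}

\begin{Lem}\label{lem:moments}
For each integer $M\ge1$ there is a level $\lambda\le CM^{3q}$ such that Eq.~\eqref{eq:trunc} holds for all $0<r\le1$.
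\end{Lem}

{\em Proof:} Let $\varphi$ be a unit vector of energy at most $3/r$. Put $X=X_r$, $R=1+rH$ and $X^{(j)}=r^\Delta\Phi((\partial_0^jF)_r)$. Then $[R,X^{(j)}]=iX^{(j+1)}$, and so
\begin{equation}
R^kX=\sum_{j=0}^k\binom kj\,i^jX^{(j)}R^{k-j}.
\end{equation}
By (F2) and the derivative bounds on $\theta$, we have $\|X^{(j)}\varphi'\|\le C^{j+1}(j!)^2\|R^q\varphi'\|$ for $\varphi'\in\D$. Fix an integer $n\ge1$. For $j\le qn$, the coefficient here is at most $CA^j$, where $A=C(qn)^2$. Starting from $\|R^k\varphi\|\le4^k$, induction on $l$ and the binomial theorem give
\begin{equation}
\|R^kX^l\varphi\|\le C^l(4+lA)^{k+ql}\qquad\hbox{whenever }k+ql\le qn.
\end{equation}
In particular, $\|X^n\varphi\|\le(C_2n)^{3qn}$, with $C_2$ independent of $n$ and $r$.

Now $X-Y_r=(1-Q)X+Q\overline X(1-Q)$ on $\D$. Also $|\overline X|^2=X^2$ on the invariant domain $\D$, so that $\||\overline X|^n\varphi'\|=\|X^n\varphi'\|$ there. By the spectral theorem for $|\overline X|$, each of the two terms, applied to $\varphi$, has norm at most $\lambda^{1-n}\|X^n\varphi\|$. Thus
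\begin{equation}
\|(X-Y_r)\varphi\|\le2\lambda^{1-n}\|X^n\varphi\|,
\label{eq:tail}
\end{equation}
and this step is valid for every $\varphi\in\D$. Take $n=2M+1$ and $\lambda=e(C_2n)^{3q}$. The right-hand side is then at most $2\lambda e^{-n}\le\lambda e^{-2M}$. $\Box$

\begin{thebibliography}{99}
\bibitem{Ford} L.H.~Ford, Proc. R. Soc. Lond. A {\bf 364}, 227 (1978).
\bibitem{Few00} C.J.~Fewster, Class. Quantum Grav. {\bf 17}, 1897 (2000).
\bibitem{FS} C.J.~Fewster and C.J.~Smith, Ann. Henri Poincar\'e {\bf 9}, 425 (2008).
\bibitem{FP} C.J.~Fewster and M.J.~Pfenning, J. Math. Phys. {\bf 47}, 082303 (2006).
\bibitem{FO} C.J.~Fewster and L.W.~Osterbrink, J. Phys. A {\bf 41}, 025402 (2008).
\bibitem{FH} C.J.~Fewster and S.~Hollands, Rev. Math. Phys. {\bf 17}, 577 (2005).
\bibitem{BCF} H.~Bostelmann, D.~Cadamuro and C.J.~Fewster, Phys. Rev. D {\bf 88}, 025019 (2013).
\bibitem{BSM} D.~Buchholz and H.~Schulz-Mirbach, Rev. Math. Phys. {\bf 2}, 105 (1990).
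\bibitem{Fliss} J.R.~Fliss, {\em Modave lectures on energy conditions in quantum field theory and semi-classical gravity}, arXiv:2605.18964.
\bibitem{BF} H.~Bostelmann and C.J.~Fewster, Commun. Math. Phys. {\bf 292}, 761 (2009).
\bibitem{MPV} A.~Much, A.G.~Passegger and R.~Verch, {\em An approximate local modular quantum energy inequality in general quantum field theory}, arXiv:2210.01145.
\bibitem{FFKP} J.R.~Fliss, B.~Freivogel, E.-A.~Kontou and D.~Pardo Santos, {\em How negative can null energy be in large N CFTs?}, arXiv:2412.10618.
\bibitem{FR} J.R.~Fliss and A.~Rolph, {\em Curious QNEIs from QNEC}, arXiv:2510.26247.
\bibitem{FrH} K.~Fredenhagen and J.~Hertel, Commun. Math. Phys. {\bf 80}, 555 (1981).
\bibitem{HO} M.~Hoffmann-Ostenhof and T.~Hoffmann-Ostenhof, Phys. Rev. A {\bf 16}, 1782 (1977).
\bibitem{Buch} D.~Buchholz, Commun. Math. Phys. {\bf 129}, 631 (1990).
\bibitem{PW} W.~Pusz and S.L.~Woronowicz, Commun. Math. Phys. {\bf 58}, 273 (1978).
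\bibitem{FV} C.J.~Fewster and R.~Verch, Commun. Math. Phys. {\bf 240}, 329 (2003).
\bibitem{Wall} A.C.~Wall, Phys. Rev. Lett. {\bf 118}, 151601 (2017).
\bibitem{CF} F.~Ceyhan and T.~Faulkner, Commun. Math. Phys. {\bf 377}, 999 (2020).
\bibitem{HL} S.~Hollands and R.~Longo, {\em A new proof of the QNEC}, arXiv:2503.04651.
\bibitem{Faulkner} T.~Faulkner, {\em Proof of the QNEC, without assumptions and under a weight}, arXiv:2611.11920.
\bibitem{HLM} S.~Hollands, R.~Longo and G.~Morsella, {\em A quantum dominant energy condition}, arXiv:2608.01814.
\bibitem{Wall12} A.C.~Wall, Phys. Rev. D {\bf 85}, 104049 (2012).
\bibitem{CTT} H.~Casini, E.~Test\'e and G.~Torroba, Phys. Rev. Lett. {\bf 118}, 261602 (2017).
\bibitem{Haag} R.~Haag, {\em Local Quantum Physics}, 2nd ed. (Springer, Berlin, 1996).
\bibitem{BW} J.J.~Bisognano and E.H.~Wichmann, J. Math. Phys. {\bf 16}, 985 (1975); {\bf 17}, 303 (1976).
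\bibitem{BFV} R.~Brunetti, K.~Fredenhagen and R.~Verch, Commun. Math. Phys. {\bf 237}, 31 (2003).
\bibitem{Araki} H.~Araki, Publ. RIMS Kyoto Univ. {\bf 13}, 173 (1977).
\bibitem{OP} M.~Ohya and D.~Petz, {\em Quantum Entropy and Its Use} (Springer, Berlin, 1993), Chaps.~5 and~12.
\end{thebibliography}

\end{document}
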